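\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}\newtheorem{example}{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\eps}{\epsilon}
\renewcommand{\labelenumi}{(\roman{enumi})}

\begin{document}

\title{Branch points and uniqueness of minimal surfaces in CAT(0) spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Every nonconstant conformal harmonic map from a surface to a space with an upper curvature bound is shown to be a local embedding outside a discrete set. For compact surfaces in CAT(0) spaces we obtain a sharp bound on the size of this set, boundary points included.

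As an application, a Jordan curve of total curvature less than $4\pi$ in a CAT(0) space bounds exactly one minimal disc, and all minimal surfaces spanning it are embedded.
\end{abstract}

\section{Introduction}

\subsection{Motivation and main results}

A classical minimal surface has isolated branch points, and much of its global behavior is governed by the total curvature of its boundary. This quantity bounds the number of branch points, by the Gauss--Bonnet formula of Sasaki and Nitsche. If it is at most $4\pi$, then the surface is embedded \cite{EWW}, and in $\R^3$ the curve bounds only one minimal disc \cite{Ni}. None of these statements requires the surface to minimize area.

The first results of this kind for singular spaces are due to Stephan Stadler \cite{St}. He proved that an area minimizing disc in a CAT(0) space, as produced by the solution of Plateau's problem \cite{LW,GW}, is a local embedding outside a set of isolated points. He also showed that such a disc is embedded if its boundary has total curvature less than $4\pi$, which is the F\'ary--Milnor theorem for CAT(0) spaces. His arguments compare the areas of competing discs.

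Our first result removes three hypotheses from his structure theorem: the surface need not minimize area, it need not be a disc, and the curvature bound may have either sign. Throughout, a \emph{minimal surface} is a nonconstant continuous map $u:M\to X$ which is conformal and harmonic in the interior of $M$. Here $M$ is a connected surface with a conformal structure, orientable or not. The \emph{intrinsic distance} $d_u(z,w)$ is the infimum of the lengths of the $u$-images of curves from $z$ to $w$.

\begin{theorem}\label{thm:local}
Let $X$ be a complete, locally CAT($\kappa$) space, $\kappa\in\R$, and let $u:M\to X$ be a minimal surface without boundary. Then there is a closed discrete set $B\subset M$ such that $u$ is a local embedding on $M\setminus B$, locally bilipschitz with respect to $d_u$.
\end{theorem}

We say that $u$ \emph{spans} the Jordan curves $\Gamma_1,\dots,\Gamma_m$ if $M$ is compact with $m\geq1$ boundary circles and $u$ restricts to a weakly monotone parametrization of $\Gamma_i$ on the $i$-th circle. We write $\tau(\Gamma)$ for the total curvature of $\Gamma$.

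\begin{theorem}\label{thm:count}
Let $X$ be a CAT(0) space and let $u:M\to X$ be a minimal surface spanning $\Gamma_1,\dots,\Gamma_m$, with $\tau:=\sum_i\tau(\Gamma_i)<\infty$. Then $u$ is a local embedding, up to and including the boundary, outside a set $B\subset M$ with
\[
\#B\leq\frac{\tau}{2\pi}-\chi(M).
\]
Moreover, no point of $X$ has more than $\frac{\tau}{2\pi}$ preimages.
\end{theorem}

Both bounds are attained for every orientable genus and every $\tau\in\{4\pi,6\pi,\dots\}$, see Example \ref{ex:star}. In the arXiv version of \cite{St}, finiteness of $B$ is stated for all rectifiable boundary curves. Example \ref{ex:infinite} shows that in this generality only discreteness holds, even for area minimizing discs.

Next we strengthen the F\'ary--Milnor theorem of \cite{St}. The following result carries the theorems of Johannes Nitsche \cite{Ni} and of Tobias Ekholm, Brian White and Daniel Wienholtz \cite{EWW} over to all CAT(0) spaces.

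\begin{theorem}\label{thm:fm}
Let $\Gamma$ be a Jordan curve of total curvature $\tau<4\pi$ in a CAT(0) space $X$.
\begin{enumerate}
\item Up to conformal reparametrization, exactly one minimal disc spans $\Gamma$.
\item Every minimal surface $u:M\to X$ spanning $\Gamma$, of any topological type, is an embedding. With $\vartheta=\sqrt{\frac{\tau}{2\pi}-1}$ it satisfies
\[
|u(z),u(w)|\geq\frac{1-\vartheta}{1+\vartheta}\,d_u(z,w)\qquad\text{for all }z,w\in M.
\]
\end{enumerate}
\end{theorem}

To our knowledge, part (i) is new already in $\R^4$. Uniqueness under the $4\pi$ bound was known in $\R^3$ and $\mathbb H^3$ \cite{Ni,LJ}. For polygons in $\R^n$, Sauvigny \cite{Sa} proved it under the bound $10\pi/3$. Recently, Alvarez, Lefeuvre, Lowe and Smith \cite{ALLS} obtained it for embedded discs spanning a curve in the boundary of a mean convex Riemannian $3$-ball, assuming pinched negative curvature and a bound on $\nabla\mathrm{Ric}$. These proofs go through the stability operator, which plays no role here.

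\subsection{Overview and further results}

\emph{On the local structure.}
For a minimal surface in a CAT(0) space the functions $\log|u,p|$ are subharmonic, as they are in $\R^n$. Each preimage of $p$ contributes an atom of mass at least one to the Riesz measure. Hence $u$ is injective near any point where this atom is smaller than two. At the remaining points the logarithm of the conformal factor, which is subharmonic by a theorem of Chikako Mese \cite{Me}, has an atom of mass at least one. So these points are isolated. A positive curvature bound only adds bounded error terms.

\medskip
\noindent\emph{On the global results.}
Stadler replaced the exterior cone of \cite{EWW} by a flat funnel glued to $X$ along $\Gamma$, and showed that an area minimizing disc stays area minimizing when the funnel is added to it. We use his construction. Our main technical result is that \emph{every} minimal surface spanning $\Gamma$ can be conformally welded to the funnel, and that the welded map is harmonic (Proposition \ref{prop:weld}). Theorems \ref{thm:count} and \ref{thm:fm}(ii) then follow by computing the total masses of the two Riesz measures above.

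For uniqueness, we extend two minimal discs to harmonic maps on $\C$. Near infinity both are conformal parametrizations of the same funnel. After an affine change of coordinates, their distance is therefore $O(|z|^{\tau/2\pi-2})$. This distance is subharmonic, so it vanishes if $\tau<4\pi$.

\medskip
\noindent\emph{On the borderline case.}
If $\tau=4\pi$, then both parts of Theorem \ref{thm:fm} can fail (Example \ref{ex:star}). The following remains true.

\begin{theorem}\label{thm:border}
Let $\Gamma$ be a Jordan curve of total curvature $4\pi$ in a CAT(0) space $X$.
\begin{enumerate}
\item If $X$ is CAT($\kappa$) for some $\kappa<0$, or a real analytic Hadamard manifold, then exactly one minimal disc spans $\Gamma$, up to conformal reparametrization.
\item A minimal surface spanning $\Gamma$ is either embedded, or it is intrinsically flat outside a finite set and its image is a geodesic cone over $\Gamma$.
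\end{enumerate}
\end{theorem}

For area minimizing discs, (ii) is due to Stadler. It is conjectured in \cite[\S5]{EWW} that a smooth Jordan curve in $\R^n$ with $\tau\leq4\pi$ bounds a unique minimal disc, at most two minimal M\"obius strips, and no other minimal surface. Theorems \ref{thm:fm} and \ref{thm:border} establish the assertion about discs for all $n$. We do not settle the rest of the conjecture, nor uniqueness at $\tau=4\pi$ in general smooth Hadamard manifolds.

\section{Preliminaries}

\subsection{Generalities}

We refer to \cite{BH} for CAT($\kappa$) spaces, which we take to be complete. Distances are written $|x,y|$, and $1$-Lipschitz maps are called \emph{short}. We put $D=\{|z|<1\}$ and $D^*=\{|w|>1\}$. Conformal maps may reverse orientation. Any four points of a CAT(0) space satisfy Reshetnyak's quadruple inequality \cite[Proposition 2.4]{Stu}:
\begin{equation}\label{eq:quad}
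|x_1,x_3|^2+|x_2,x_4|^2\leq|x_2,x_3|^2+|x_4,x_1|^2+2\,|x_1,x_2|\,|x_3,x_4|.
\end{equation}

The \emph{total curvature} of a closed geodesic polygon with angles $\alpha_i$ is $\sum(\pi-\alpha_i)$. For a closed curve in a CAT(0) space one takes the supremum over inscribed polygons. Refining a polygon does not decrease its total curvature. Curves of finite total curvature are rectifiable, and $\tau(\Gamma)\geq2\pi$ for every Jordan curve \cite{AB}.

\subsection{Subharmonic functions}

Inequalities involving $\Delta$ are meant in the sense of distributions. We use the following standard facts, see \cite[Chapter 3]{Ho}. Let $h\not\equiv-\infty$ be a function on a planar domain such that $h+C|z|^2$ is subharmonic. Then $\frac1{2\pi}\Delta h(\{z\})$ is the largest number $\nu$ for which $h(w)\leq\nu\log|w-z|+O(1)$ near $z$. If such functions $h_j$, with a common constant $C$ and a common upper bound, converge pointwise to $h$, then they converge in $L^1_{loc}$. The circular means of a subharmonic function on an annulus are convex in the logarithm of the radius.

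\subsection{Harmonic maps}

We use the Sobolev theory of Korevaar and Schoen \cite{KS}. The energy density of a map $U\in W^{1,2}(\Omega,X)$, $\Omega\subset\C$, is the weak limit of measures
\begin{equation}\label{eq:density}
e_U(z)=\lim_{r\to0}\frac4{r^2}\cdot\frac1{\pi r^2}\int_{B_r(z)}|U(z),U(w)|^2\,dw .
\end{equation}
The map is \emph{conformal}, with \emph{conformal factor} $\lambda=\lambda_U$, if its approximate metric differential is almost everywhere $\lambda$ times the Euclidean norm. In this case $e_U=2\lambda^2$, the area of $U$ on a set $A$ is $\area(A)=\int_A\lambda^2$, and $|\nabla(F\circ U)|\leq\lambda$ for every short function $F$. A continuous map is \emph{harmonic} if it locally minimizes energy. We rely on three known results.

\begin{itemize}
\item[(H1)] Energy is lower semicontinuous under $L^2$ convergence. On a bounded smooth domain, a sequence of bounded energy with values in a compact set subconverges in $L^2$. In a CAT(0) space the Dirichlet problem is solvable, and bounded data give a bounded solution \cite{KS}. Harmonic maps into locally CAT($\kappa$) spaces are locally Lipschitz \cite{KS,B1}.

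\item[(H2)] Let $u$ be a harmonic map into a CAT($\kappa$) space and $F$ a Lipschitz function with $F''\geq a$ along unit speed geodesics. Then $\Delta(F\circ u)\geq a\,e_u$. See \cite{LS}, and \cite{GS,Fu} for earlier versions.

\item[(H3)] The conformal factor of a minimal surface in a CAT($\kappa$) space satisfies $\log\lambda\in L^1_{loc}$ and $\Delta\log\lambda\geq-\kappa\lambda^2$ \cite{Me}.
\end{itemize}

By (H1) and (H3), $\lambda$ is positive almost everywhere and has a representative for which $\log\lambda+C|z|^2$ is locally subharmonic. We always use this upper semicontinuous representative. The $u$-image of \emph{every} segment $[z,w]$ in a chart then has length at most $\int_{[z,w]}\lambda$. Indeed, this holds for almost all parallel segments, and Fatou's lemma applies.

\section{The local structure of minimal surfaces}\label{sec:local}

In this section $u:M\to X$ is a minimal surface without boundary. We treat two settings at once, and define a function $\rho_p$ on $M$ for each $p\in X$:
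\begin{itemize}
\item $\kappa=0$, the space $X$ is CAT(0), and $\rho_p=|u,p|$;
\item $\kappa=1$, the space $X$ is CAT(1) of diameter less than $\pi/2$, and $\rho_p=2\sin(|u,p|/2)$.
\end{itemize}
Theorem \ref{thm:local} is local, so after rescaling it reduces to the second setting.

In the second setting, $F=2-2\cos|\cdot,p|$ satisfies $F''\geq2-F$ along geodesics. We apply (H2) on small balls, where $2-F$ is almost constant. In both settings we obtain
\begin{equation}\label{eq:rho}
\Delta\rho_p^2\geq(4-2\kappa\rho_p^2)\lambda^2,\qquad|\nabla\rho_p|\leq\lambda,\qquad\rho_p\leq|u,p| .
\end{equation}

\subsection{Densities}

The first lemma takes the place of the monotonicity formulas in \cite{St,B2}.

\begin{lemma}\label{lem:mu}
The distribution $\mu_p:=\frac1{2\pi}(\Delta\log\rho_p+\kappa\lambda^2)$ is a nonnegative Radon measure on $M$. If $O\subset M$ is open and $O\cap\{\rho_p\leq R\}$ is compact, then
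\[
\area(O\cap\{\rho_p<R\})\leq\pi R^2\mu_p(O).
\]
\end{lemma}

\begin{proof}
Put $\Psi_R(t)=\frac12\log t$ for $t\geq R^2$ and $\Psi_R(t)=\log R+\frac{t-R^2}{2R^2}$ for $t\leq R^2$. The derivative $\Psi_R'$ is positive and Lipschitz. The chain rule and \eqref{eq:rho} give
\begin{equation}\label{eq:psi}
\Delta\Psi_R(\rho_p^2)+\kappa\lambda^2\geq\frac{2\lambda^2}{R^2}\,\mathbf 1_{\{\rho_p<R\}} .
\end{equation}
As $R\to0$, the functions $\Psi_R(\rho_p^2)$ decrease to $\log\rho_p$. This limit is not identically $-\infty$ on any open set, because $\lambda>0$ almost everywhere. The first claim follows. For the second, note that $\Psi_R(\rho_p^2)-\log\rho_p$ has compact support in $O$. Hence the left hand side of \eqref{eq:psi} has mass $2\pi\mu_p(O)$ on $O$.
\end{proof}

By (H3), $\omega:=\frac1{2\pi}(\Delta\log\lambda+\kappa\lambda^2)$ is also a nonnegative Radon measure. Neither measure depends on the conformal chart. We define the \emph{order} of $u$ at $z$ and the \emph{branch set} by
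\[
\ord(z):=\mu_{u(z)}(\{z\}),\qquad B:=\{z\in M:\ord(z)\geq2\}.
\]

\begin{lemma}\label{lem:order}
For all $z\in M$ we have $1\leq\ord(z)\leq1+\omega(\{z\})$. Consequently, for every Borel set $A\subset M$ and every $p\in X$,
\[
\#(u^{-1}(p)\cap A)\leq\mu_p(A),\qquad\#(B\cap A)\leq\omega(A).
\]
In particular, $B$ and all fibers of $u$ are closed and discrete.
\end{lemma}

\begin{proof}
The lower bound holds because $u$ is locally Lipschitz. Let $\nu=\ord(z)$ and $p=u(z)$, so that $\rho_p(w)\leq C|w-z|^\nu$ near $z$. Testing \eqref{eq:rho} with a cutoff function gives, for small $r$,
\[
\int_{B_{2r}(z)}\lambda^2\leq\frac{C}{r^2}\int_{B_{4r}(z)}\rho_p^2\leq C'r^{2\nu}.
\]
Up to a smooth positive factor, $\lambda^2$ is subharmonic. The mean value inequality thus yields $\lambda(w)\leq C''|w-z|^{\nu-1}$. Hence $\omega(\{z\})\geq\nu-1$.
\end{proof}

\subsection{Intrinsic and extrinsic distances}

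\begin{lemma}\label{lem:chord}
Let $O\subset M$ be open and $z,w\in O$. Put $p=u(z)$, $\delta=|u(z),u(w)|$, $\ell=d_u(z,w)$ and $R=\frac{\ell+\delta}2$. If $\ell>0$ and $O\cap\{\rho_p\leq R\}$ is compact, then
\[
1+\Big(\frac{\ell-\delta}{\ell+\delta}\Big)^2\leq e^{\kappa R^2/2}\mu_p(O).
\]
\end{lemma}

\begin{proof}
The open $d_u$-balls of radius $R$ about $z$ and of radius $R-\delta$ about $w$ are disjoint. By the compactness assumption, both lie in $O\cap\{\rho_p<R\}$. In view of Lemma \ref{lem:mu}, it suffices to show that a relatively compact $d_u$-ball of radius $t$ has area $A(t)\geq\pi t^2e^{-\kappa t^2/2}$.

By approximation we may assume that its center $x$ satisfies $\lambda(x)>0$. The function $r=d_u(x,\cdot)$ is locally Lipschitz, with $|\nabla r|\leq\lambda$ and $\rho_{u(x)}\leq r$. Testing \eqref{eq:rho} with cutoff functions of $r$ gives $(4-2\kappa t^2)A(t)\leq2tA'(t)$ for almost all $t$. Thus $A(t)\,t^{-2}e^{\kappa t^2/2}$ is nondecreasing.

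Given $\eps>0$, upper semicontinuity of $\lambda$ shows that for small $t$ the ball contains the coordinate disc of radius $t/(\lambda(x)+\eps)$ about $x$. The mean value inequality for $\lambda^2$ now gives $\lim_{t\to0}A(t)\,t^{-2}\geq\pi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
By Lemma \ref{lem:order}, $B$ is closed and discrete. Let $z_0\notin B$ and $p_0=u(z_0)$. Choose a coordinate disc $O$ about $z_0$ and $\eps>0$ such that $p_0\notin u(\partial O)$ and $\mu_{p_0}(\bar O)<2-\eps$.

As $p\to p_0$, the functions $\log\rho_p$ converge to $\log\rho_{p_0}$ pointwise, hence in $L^1_{loc}$. So $\mu_p\to\mu_{p_0}$ weakly, and $\mu_p(\bar O)<2-\eps$ for all $p$ near $p_0$. By Lemma \ref{lem:order}, such points $p$ have at most one preimage in $O$. Hence $u$ embeds a compact neighborhood of $z_0$. For $z,w$ close to $z_0$, Lemma \ref{lem:chord} applies with small $R$ and bounds $\delta/\ell$ from below.
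\end{proof}

\section{Extending minimal surfaces}

In this section $Y$ denotes a CAT(0) space.

\subsection{A criterion for harmonicity}

By (H2), a harmonic map $U:\Omega\to Y$ satisfies
\begin{equation}\label{eq:star}
\Delta|U,q|^2\geq2e_U\qquad\text{for all }q\in Y.
\end{equation}
We need the converse, which is in the spirit of Ishihara's theorem for smooth maps \cite{Is}. The use of \eqref{eq:quad} to compare harmonic maps goes back to \cite{KS}.

\begin{lemma}\label{lem:crit}
Let $U,V\in W^{1,2}(\Omega,Y)$ be bounded maps which satisfy \eqref{eq:star}. Then both have harmonic representatives, and $|U,V|$ is subharmonic. If both are conformal, then $\Delta|U,V|^2\geq4(\lambda_U-\lambda_V)^2$.
\end{lemma}

\begin{proof}
Write $d=|U,V|$, and let $\mathcal M_r$ denote the mean over $w\in B_r(z)$. By \eqref{eq:star} and Green's formula, at each Lebesgue point $z$ of $U$ we have, for all $q$ simultaneously,
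\[
\mathcal M_r|U(w),q|^2\geq|U(z),q|^2+2(k_r*e_U)(z).
\]
Here $k_r\geq0$ is a radial kernel supported in $\bar B_r(0)$ with integral $r^2/8$. We use this with $q=V(z)$, and also with the roles of $U$ and $V$ exchanged.

Put $a=|U(z),U(w)|$ and $b=|V(z),V(w)|$. Applying \eqref{eq:quad} to either pair of opposite sides gives
\[
|U(w),V(z)|^2+|U(z),V(w)|^2\leq d(z)^2+d(w)^2+a^2+b^2-Q,
\]
where $Q$ is either of $(a-b)^2$ and $(d(z)-d(w))^2$. Taking means, we find for almost all $z$
\[
\mathcal M_r d^2-d(z)^2\geq2k_r*(e_U+e_V)-\mathcal M_r(a^2+b^2)+\mathcal M_rQ .
\]
Multiply by $8/r^2$ and let $r\to0$. The left hand side tends to $\Delta d^2$ as a distribution. The first two terms on the right cancel in the limit, by \eqref{eq:density}. Approximate differentiability and Fatou's lemma, applied to the last term, give $\Delta d^2\geq2|\nabla d|^2$, and in the conformal case also $\Delta d^2\geq4(\lambda_U-\lambda_V)^2$. The first inequality makes $\sqrt{d^2+\eps}$ subharmonic for all $\eps>0$. Hence $d$ is subharmonic.

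Finally, on a small disc let $V$ be the harmonic map with the same trace as $U$. Then $d$ is nonnegative, subharmonic and has trace zero. So $U=V$ almost everywhere on the disc.
\end{proof}

\subsection{Boundary behavior}

Let $\Gamma\subset Y$ be a Jordan curve of length $L<\infty$ with arc length parametrization $\gamma:\R/L\Z\to\Gamma$. On the cylinder $\R/2\pi\Z\times[0,2y_0)$ we use the coordinate $x+iy$. A \emph{minimal collar} of $\Gamma$ is a minimal surface $u$ defined on this cylinder such that $u(x)=\gamma(s(x))$, where $s$ is continuous and nondecreasing with $s(x+2\pi)=s(x)+L$.

Part (i) of the next lemma follows the proof of the F.~and M.~Riesz theorem on conformal maps; see also \cite{Me0} for boundary monotonicity. Part (ii) says that $u$ leaves $\Gamma$ orthogonally.

\begin{lemma}\label{lem:bdry}
Let $u$ be a minimal collar of $\Gamma$.
\begin{enumerate}
\item The function $s$ is absolutely continuous, $s'>0$ almost everywhere, and $\lambda(\cdot+iy)\to s'$ in $L^1$ as $y\to0$. The energy of $u$ on $\{y<y_0\}$ is finite.
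\item As $y\to0$, both $\frac1y|u(x+iy),u(x)|$ and $\frac1y|u(x+iy),\Gamma|$ converge to $s'(x)$ in $L^1(dx)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By Lemma \ref{lem:crit}, the function $\frac1\eps|u(z+\eps),u(z)|$ is subharmonic. So its integral over the circle at height $y$ is convex in $y$. This integral is at most $L$ at $y=0$, and it is bounded independently of $\eps$ at $y=y_0$. Letting $\eps\to0$ gives $\int\lambda(x+iy)\,dx\leq L+Cy$ for almost all $y<y_0$. The left hand side is convex in $y$, so this holds for all $0<y<y_0$. By lower semicontinuity of length,
\begin{equation}\label{eq:length}
\lim_{y\to0}\int\lambda(x+iy)\,dx=L .
\end{equation}

Let $b\in L^2$ be a weak limit of $\sqrt\lambda(\cdot+iy_k)$ for some sequence $y_k\to0$. Then $\int b^2\leq L$. We apply the maximum principle to the subharmonic function $\sqrt\lambda$ on $\{y_k\leq y\leq y_0\}$ and let $k\to\infty$. This gives $\sqrt\lambda(\cdot+iy)\leq P_y*b+Cy$, where $P_y$ is the periodic Poisson kernel. Hence the positive part of $\lambda(\cdot+iy)-b^2$ tends to zero in $L^1$. Together with \eqref{eq:length} this shows that $\lambda(\cdot+iy)\to b^2$ in $L^1$ and $\int b^2=L$.

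Again by lower semicontinuity of length, $s(x_2)-s(x_1)\leq\int_{x_1}^{x_2}b^2$ for $x_1<x_2$. Equality holds over a full period, so it holds on every interval. Thus $s$ is absolutely continuous and $s'=b^2$.

The circular means of $\log\lambda$ are convex in $y$, hence bounded below as $y\to0$. Fatou's lemma for $\lambda-\log\lambda\geq0$ gives $\int\log s'>-\infty$, so $s'>0$ almost everywhere.

Finally, test \eqref{eq:star} with $\min(y/\eps,1)$ times a fixed cutoff function. This bounds the energy on $\{\eps<y<y_0\}$ by $C+\frac C\eps\int_{\{y<\eps\}}\lambda$, which stays bounded by \eqref{eq:length}.

(ii) Set $\lambda=s'$ on the real axis. For $z,w$ in the closed upper half-plane,
\begin{equation}\label{eq:seg}
\frac{|u(x+rz),u(x+rw)|}r\leq|z-w|\int_0^1\lambda\big(x+r(z+t(w-z))\big)\,dt .
\end{equation}
By (i), the right hand side tends to $|z-w|\,s'(x)$ in $L^1(dx)$ as $r\to0$. Both functions in (ii) are bounded by \eqref{eq:seg} with $z=i$, $w=0$. It therefore suffices to show that every null sequence has a subsequence $(r_k)$ with
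\begin{equation}\label{eq:orth}
\liminf_k\frac{|u(x+ir_k),\Gamma|}{r_k}\geq s'(x)\qquad\text{for almost all }x.
\end{equation}
Choose the subsequence so that almost every $x$ has the following properties, with $a=s'(x)>0$.
\begin{itemize}
\item The right hand side of \eqref{eq:seg} tends to $a|z-w|$ for all $z,w$ with rational coordinates.
\item $\lambda(x+r_k\,\cdot)\to a$ in $L^1_{loc}$ of the open half-plane.
\item $s$ is differentiable at $x$, and the boundary curve has metric speed $a$ at $x$.
\end{itemize}
Fix such an $x$, and let $d_k(z,w)$ be the left hand side of \eqref{eq:seg} for $r=r_k$.

The subharmonic functions $\lambda(x+r_k\,\cdot)$ are locally uniformly bounded in the open half-plane, so the $d_k$ are locally uniformly Lipschitz there. Any sublimit $d$ satisfies $d(z,w)\leq a|z-w|$ and, by \eqref{eq:star}, $\Delta_zd^2\geq4a^2$. Thus $d^2-a^2|z-w|^2$ is subharmonic in $z$, nonpositive, and zero at $z=w$. So it vanishes identically, and $d_k(z,w)\to a|z-w|$ in the open half-plane. For rational $t$ and $\eps>0$ we have $d_k(i,t)\geq d_k(i,t+i\eps)-d_k(t+i\eps,t)$. Letting $k\to\infty$ and then $\eps\to0$, we get $\liminf d_k(i,t)\geq a|i-t|\geq a$.

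Let $u(x+r_kt_k)$, with $|r_kt_k|\leq\pi$, be a point of $\Gamma$ nearest to $u(x+ir_k)$. Its distance from $u(x)$ is $O(r_k)$. The boundary curve is injective and has positive speed at $x$, so $(t_k)$ is bounded. If $t_k\to t_*$ along a subsequence, then $\limsup d_k(t_k,t)\leq a|t_*-t|$ along it, by differentiability of $s$. Taking $t$ rational and close to $t_*$ proves \eqref{eq:orth}.
\end{proof}

\subsection{Welding}

Let $u_-$ and $u_+$ be minimal collars of $\Gamma$, with boundary values $\gamma\circ s_\pm$. We view $u_-$ as a map on an annulus in $\bar D$, via $z=e^{-y+ix}$, and $u_+$ as a map on an annulus in $\overline{D^*}$, via $w=e^{y+ix}$.

\begin{proposition}\label{prop:weld}
Suppose that every geodesic from the image of $u_-$ to the image of $u_+$ meets $\Gamma$. Then there are a Jordan curve $J\subset\C$ and biholomorphic maps $f$ from $D$ onto its inside and $g$ from $D^*$ onto its outside, with $g(w)=w+O(1/w)$, such that $u_-\circ f^{-1}$ and $u_+\circ g^{-1}$ fit together to a minimal surface on a neighborhood of $J$.
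\end{proposition}

The homeomorphism $s_+^{-1}\circ s_-$ need not be quasisymmetric. We first weld almost everywhere, in the sense of Hamilton \cite{Ha}. Continuity is recovered at the end from Lemma \ref{lem:order}.

\begin{proof}
\emph{Step 1: the maps $f$ and $g$.}
Let $y_j\to0$. Choose positive trigonometric polynomials which majorize the upper semicontinuous functions $\lambda_\pm(\cdot+iy_j)$ and are $\frac1j$-close to them in $L^1$. Normalize their integrals to be $L$ and take primitives. By Lemma \ref{lem:bdry}, this gives analytic diffeomorphisms $s_{\pm,j}:\R/2\pi\Z\to\R/L\Z$ which converge to $s_\pm$ uniformly, with derivatives converging in $L^1$. The curves
\[
c_{\pm,j}(\sigma)=u_\pm\big(s_{\pm,j}^{-1}(\sigma)+iy_j\big)
\]
are $2$-Lipschitz for large $j$ and converge uniformly to $\gamma$. Put $\eps_j=\frac1j+\sup|c_{-,j},c_{+,j}|$. Parametrize the geodesic homotopy from $c_{-,j}$ to $c_{+,j}$ by the flat cylinder $Z_j=\R/L\Z\times[0,\eps_j]$. By convexity of the metric, its energy is at most $5L\eps_j$.

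Glue $\{|z|\leq e^{-y_j}\}$ and $\{|w|\geq e^{y_j}\}\cup\{\infty\}$ to the two ends of $Z_j$ by means of $s_{\pm,j}$. The result is a Riemann sphere. Uniformizing it, we obtain conformal embeddings $f_j$, $g_j$ and $h_j$ of the disc, the exterior disc and $Z_j$, whose images tile $\C$. We normalize them by $g_j(w)=w+O(1/w)$. By Koebe's theorem, the images of $f_j$ and $h_j$ are uniformly bounded, and hence so are their Dirichlet integrals. Along a subsequence, $f_j\to f$ on $D$ and $g_j\to g$ on $D^*$ locally uniformly. Here $g(w)=w+O(1/w)$ is univalent, and $f$ is univalent or constant.

The maps $f_j(e^{-y_j}\cdot)$ and $g_j(e^{y_j}\cdot)$ are uniformly bounded near the unit circle and converge weakly in $W^{1,2}$ there. So their traces converge in $L^2$ to those of $f$ and $g$. Since $s_{\pm,j}'\to s_\pm'$ in $L^1$, the functions $h_j(\cdot,0)$ and $h_j(\cdot,\eps_j)$ converge weakly to $f\circ s_-^{-1}$ and $g\circ s_+^{-1}$, where traces are viewed as functions of $x$. On the other hand,
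\[
\int|h_j(\sigma,\eps_j)-h_j(\sigma,0)|^2d\sigma\leq\eps_j\int_{Z_j}|\nabla h_j|^2\to0 .
\]
We conclude that
\begin{equation}\label{eq:ae}
f\circ s_-^{-1}=g\circ s_+^{-1}\qquad\text{almost everywhere on }\R/L\Z .
\end{equation}
The trace of $g$ is not a constant $c$, because $(g-c)/w$ is a nonzero bounded holomorphic function. So $f$ is univalent. By Hurwitz's theorem, $f(D)$ and $g(D^*)$ are disjoint. Put $K=\C\setminus(f(D)\cup g(D^*))$.

\emph{Step 2: the limit map.}
For $0<\delta\leq y_0/2$ consider the annulus
\[
O_\delta=\C\setminus\big(f(\{|z|\leq e^{-\delta}\})\cup g(\{|w|\geq e^\delta\})\big)\supset K,
\]
and let $O=O_{y_0/2}$. For large $j$, the set $O_\delta$ misses $f_j(\{|z|\leq e^{-2\delta}\})$ and $g_j(\{|w|\geq e^{2\delta}\})$. Hence $u_-\circ f_j^{-1}$, $u_+\circ g_j^{-1}$ and the geodesic homotopy combine to a Sobolev map $U_j:O\to Y$. By conformal invariance, its energy on $O_\delta$ is at most
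\[
\int_{\{y<2\delta\}}(e_{u_-}+e_{u_+})+5L\eps_j .
\]
The images of the homotopies are compact and converge to $\Gamma$, so all $U_j$ take values in one compact set. By (H1), a subsequence converges to a bounded map $U\in W^{1,2}(O,Y)$. It equals $u_-\circ f^{-1}$ on $O\cap f(D)$ and $u_+\circ g^{-1}$ on $O\cap g(D^*)$. Using lower semicontinuity on $O_\delta$ and letting $\delta\to0$, we see that $e_U=0$ almost everywhere on $K$. In particular, $U$ is conformal.

\emph{Step 3: $U$ satisfies \eqref{eq:star}.}
Fix $q\in Y$ and $0\leq\eta\in C_c^\infty(O)$. Put $F=|\cdot,q|^2$, $\eta_-=\eta\circ f$ and $\eta_+=\eta\circ g$. Since $K$ carries no energy, we have to show that $I_-+I_+\leq0$, where
\[
I_\pm=\int\nabla\eta_\pm\cdot\nabla(F\circ u_\pm)+4\eta_\pm\lambda_\pm^2\ dx\,dy .
\]
The functions $\eta_\pm$ are bounded and lie in $W^{1,2}$. By \eqref{eq:ae}, their traces are $\bar\eta\circ s_\pm$ for one bounded function $\bar\eta\geq0$ on $\R/L\Z$. Testing \eqref{eq:star} for $u_\pm$ with $\eta_\pm\min(y/\eps,1)$ gives, as $\eps\to0$,
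\[
I_\pm\leq-\frac1\eps\int_{\{y<\eps\}}\eta_\pm\,\partial_y(F\circ u_\pm)+o(1).
\]
We may replace $\eta_\pm$ by its trace in this integral. Indeed, the error is at most the product of the $L^2$ norms of $\nabla\eta_\pm$ and $\nabla(F\circ u_\pm)$ on $\{y<\eps\}$, which tends to zero. Now integrate in $y$ and substitute $x=x_\pm(\sigma):=s_\pm^{-1}(\sigma)$. This gives
\begin{equation}\label{eq:flux}
I_-+I_+\leq-\int_0^L\bar\eta\,(N_-^\eps+N_+^\eps)\,d\sigma+o(1),\qquad
N^\eps_\pm=\frac{F(p_\pm)-F(p)}{\eps\,l_\pm},
\end{equation}
where $p=\gamma(\sigma)$, $p_\pm=u_\pm(x_\pm+i\eps)$ and $l_\pm=s_\pm'(x_\pm)$.

By Lemma \ref{lem:bdry}(ii), along a suitable sequence $\eps\to0$ the functions $N_\pm^\eps$ are uniformly integrable, and for almost every $\sigma$ both $|p_\pm,p|$ and $|p_\pm,\Gamma|$ equal $\eps l_\pm+o(\eps)$. The geodesic $p_-p_+$ meets $\Gamma$, so $|p_-,p_+|\geq\eps(l_-+l_+)-o(\eps)$. Let $t=l_-/(l_-+l_+)$, and let $m$ be the point of this geodesic with $|p_-,m|=t|p_-,p_+|$. The CAT(0) inequality gives
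\[
|p,m|^2\leq(1-t)|p,p_-|^2+t|p,p_+|^2-t(1-t)|p_-,p_+|^2\leq o(\eps^2).
\]
As $F$ is convex and locally Lipschitz, $F(p)\leq(1-t)F(p_-)+tF(p_+)+o(\eps)$. This means that $\liminf(N_-^\eps+N_+^\eps)\geq0$. Fatou's lemma and \eqref{eq:flux} give $I_-+I_+\leq0$.

\emph{Step 4: $K$ is a Jordan curve.}
By Lemma \ref{lem:crit}, $U$ is a minimal surface. Its conformal factor is positive almost everywhere, so $K$ is a null set. Its fibers are discrete by Lemma \ref{lem:order}.

The cluster set of $f$ at a point $\zeta\in\partial D$ is a continuum in $K$ which $U$ maps to $u_-(\zeta)$. So it is a single point, and $f$ extends continuously to $\bar D$. The extension is injective on $\partial D$, because $u_-$ is. The same holds for $g$. Thus $f(D)$ is the inside of the Jordan curve $f(\partial D)$, and $g(D^*)$ is the outside of the Jordan curve $J=g(\partial D)$. Since $K$ is null, $f(D)$ is dense in the inside of $J$. Two Jordan domains with the same closure coincide, so $f(D)$ is the inside of $J$.
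\end{proof}

\subsection{Funnel extensions}

Let $\Gamma$ be a Jordan curve of length $L$ and total curvature $\tau<\infty$ in a CAT(0) space $X$. We recall Stadler's funnel construction \cite[Section 3.1]{St} in coordinates.

Let $\sigma,\theta:\R\to\R$ be nondecreasing functions with $\sigma(\xi+1)=\sigma(\xi)+L$ and $\sigma(\xi)+\theta(\xi)=(L+\tau)\xi$. Let $E$ be the length space obtained from $\R/\Z\times[0,\infty)$ with the line element
\[
dt^2+(d\sigma+t\,d\theta)^2
\]
by identifying points at distance zero. It is a complete half-cylinder. Its interior is flat, with developing map $(\xi,t)\mapsto\int_0^\xi e^{i\theta}d\sigma-ite^{i\theta(\xi)}$. The boundary is parametrized by the arc length $\sigma\in\R/L\Z$, and $(\xi,t)\mapsto(\xi,0)$ is a short retraction onto it. Each curve $t=\mathrm{const}>0$ has length $L+t\tau$ and total geodesic curvature $\tau$. We call $E$ a \emph{funnel}.

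\begin{proposition}[Stadler]\label{prop:funnel}
There is a funnel $E$ such that the space $X\cup_\gamma E$, obtained by gluing $\partial E$ to $\Gamma$ by arc length, is CAT(0).
\end{proposition}

For a polygon, $E$ consists of a half-strip on each edge and a sector of angle $\pi-\alpha_i$ at each vertex. The claim then follows from Reshetnyak's gluing theorem and the Cartan--Hadamard theorem. In general one passes to a limit along inscribed polygons whose mesh tends to zero and whose total curvature tends to $\tau$. The corresponding functions $\sigma,\theta$ subconverge uniformly, which gives the description above.

\begin{lemma}\label{lem:end}
There is a minimal surface $\varphi:\overline{D^*}\to X\cup_\gamma E$ which maps $D^*$ conformally and bijectively onto the interior of $E$ and restricts to a minimal collar of $\Gamma$. As $w\to\infty$, its conformal factor is comparable to $|w|^{\tau/2\pi-1}$. For each fixed point $p$, the distance $|\varphi(w),p|$ is comparable to $|w|^{\tau/2\pi}$.
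\end{lemma}

\begin{proof}
The segments $\xi=\mathrm{const}$, $0<t<1$, form a family of modulus at least $L$, and $\int_1^\infty\frac{dt}{L+t\tau}=\infty$. So the interior of $E$ is the image of a conformal diffeomorphism $\varphi$ defined on $D^*$, with $t\to\infty$ as $w\to\infty$. We choose its orientation to match $\gamma$. By the length--area proof of Carath\'eodory's theorem, $\varphi$ extends continuously to the unit circle, with monotone boundary values. The interior of $E$ is a flat open subset of $X\cup_\gamma E$, so $\varphi$ is harmonic.

The function $\log\lambda_\varphi$ is harmonic. By Gauss--Bonnet, its flux through the circles $|w|=\mathrm{const}$ is $\tau-2\pi$. Hence $\lambda_\varphi=|w|^{\tau/2\pi-1}|e^{\psi}|$ with $\psi$ holomorphic on $D^*$. A zero-free holomorphic function $G$ such that $|G||dw|$ is complete at $\infty$ has at most a pole there \cite[Lemma 9.6]{Os}. Applied to $G=w^Ne^\psi$ with $N$ large, this shows that $e^\psi$ is meromorphic at $\infty$. As it has a single-valued logarithm, $\psi$ is bounded near $\infty$. The estimate for distances follows by integration.
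\end{proof}

\begin{proposition}\label{prop:ext}
Let $u:M\to X$ be as in Theorem \ref{thm:count}. Then $u$ extends to a proper minimal surface without boundary $\hat u:\hat M\to\hat X$ in a CAT(0) space $\hat X\supset X$, such that $d_{\hat u}=d_u$ on $M$. The measures of $\hat u$ satisfy
\[
\omega(\hat M)=\frac\tau{2\pi}-\chi(M),\qquad\mu_p(\hat M)=\frac\tau{2\pi}\quad\text{for all }p\in\hat X .
\]
\end{proposition}

\begin{proof}
Let $\hat X$ be obtained from $X$ by attaching funnels $E_i$ along the curves $\Gamma_i$, one after another. It has a short retraction onto $X$, so $u$ is also minimal in $\hat X$. Every path from $X$ to $E_i$ meets $\Gamma_i$.

Each boundary circle of $M$ has a neighborhood which is conformally a cylinder. Proposition \ref{prop:weld} welds the restriction of $u$ to this neighborhood to the map $\varphi_i$ of Lemma \ref{lem:end}. This produces $\hat u$. Topologically, $\hat M$ is $M$ with the $E_i$ attached. Retracting the funnels does not increase the lengths of images of curves, so $d_{\hat u}=d_u$ on $M$.

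Choose a smooth conformal metric on $\hat M$ which agrees with $\lambda^2|dz|^2$ outside a compact set. The logarithms of the two conformal factors differ by a function of compact support. So the integral of the Gauss curvature of the smooth metric is $-2\pi\omega(\hat M)$. By Gauss--Bonnet, it is also $2\pi\chi(M)-\tau$.

On the $i$-th end, $\log|\hat u,p|=\frac{\tau(\Gamma_i)}{2\pi}\log|w|+O(1)$. The circular means of this function are convex in $\log|w|$, so their slopes tend to $\tau(\Gamma_i)/2\pi$. By Green's formula, $\mu_p(\hat M)$ is the sum of these limits.
\end{proof}

\section{Boundaries of finite total curvature}

\subsection{Branch points and embeddedness}

\begin{proof}[Proof of Theorem \ref{thm:count}]
Apply Section \ref{sec:local} to the extension $\hat u$, with $\kappa=0$. By Lemma \ref{lem:order} and Proposition \ref{prop:ext}, its branch set has at most $\frac\tau{2\pi}-\chi(M)$ points, and its fibers have at most $\frac\tau{2\pi}$ points. By the proof of Theorem \ref{thm:local}, $\hat u$ is a local embedding outside its branch set. Restrict to $M$.
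\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fm}(ii)]
By Theorem \ref{thm:count}, $u$ is injective, hence an embedding. Lemma \ref{lem:chord}, applied to $\hat u$ with $O=\hat M$, gives $\frac{\ell-\delta}{\ell+\delta}\leq\vartheta$. This is the claimed inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:border}(ii)]
Suppose that $p\in X$ has two preimages. They carry all of the mass $\mu_p(\hat M)=2$. So $h=\log\rho_p$ is harmonic on their complement, and there
\[
4\lambda^2\leq\Delta\rho_p^2=4|\nabla\rho_p|^2\leq4\lambda^2 .
\]
Thus $\lambda=e^h|\nabla h|$, and $\log\lambda$ is harmonic away from the poles and the critical points of $h$. Each critical point is an atom of $\omega$ of mass at least one, so there are finitely many.

The gradient lines of $h$ which run from a pole to infinity fill a dense set. Since $|\nabla\rho_p|=\lambda$, their images are geodesic rays from $p$. By properness, all of $\hat u(\hat M)$ is a union of rays from $p$. Each of these rays leaves the convex set $X$ at a point of $\Gamma$. Hence $u(M)=\hat u(\hat M)\cap X$ is the geodesic cone over $\Gamma$ with tip $p$.
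\end{proof}

\subsection{Uniqueness}

\begin{proof}[Proof of Theorems \ref{thm:fm}(i) and \ref{thm:border}(i)]
Every rectifiable Jordan curve in a CAT(0) space is spanned by a minimal disc \cite{LW,GW}. Let $u_1,u_2:\bar D\to X$ be two such discs for $\Gamma$, with boundaries oriented like $\gamma$. We weld both to the same map $\varphi$. Proposition \ref{prop:weld} gives conformal maps $f_k,g_k$ and minimal surfaces $\hat u_k:\C\to\hat X$, $k=1,2$, with
\[
\hat u_k\circ f_k=u_k,\qquad\hat u_k\circ g_k=\varphi,\qquad g_k^{-1}(z)=z+O(1/z).
\]
By Lemma \ref{lem:end}, for large $|z|$,
\begin{equation}\label{eq:decay}
|\hat u_1(z),\hat u_2(z)|\leq C|z|^{\frac\tau{2\pi}-1}\,|g_1^{-1}(z)-g_2^{-1}(z)|\leq C'|z|^{\frac\tau{2\pi}-2}.
\end{equation}
By Lemma \ref{lem:crit}, the left hand side is subharmonic on $\C$. Since $\tau\leq4\pi$, it is bounded, hence equal to a constant $c$.

Suppose that $c=0$. The sets $g_k(D^*)=\hat u_k^{-1}(\hat X\setminus X)$ then agree, and so do the sets $f_k(D)$. Thus $u_1=u_2\circ(f_2^{-1}\circ f_1)$, as claimed. If $\tau<4\pi$, then \eqref{eq:decay} forces $c=0$. This proves Theorem \ref{thm:fm}(i).

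Now let $\tau=4\pi$ and $c>0$. If $g_2(D^*)$ were contained in $g_1(D^*)$, then the Schwarz lemma would give $g_1=g_2$, and so $c=0$. Hence the open set $f_1(D)\cap g_2(D^*)$ is nonempty. By the last assertion of Lemma \ref{lem:crit}, $\hat u_1$ and $\hat u_2$ have the same conformal factor. Since the funnel is flat, $\log\lambda_{u_1}$ is harmonic on a nonempty open subset of $D$. If $X$ is CAT($\kappa$) with $\kappa<0$, this contradicts (H3).

Let $X$ be a real analytic Hadamard manifold. Then $u_1$ is analytic in $D$, so its Gauss curvature vanishes at all regular points. By the Gauss equation, $u_1$ is totally geodesic there. The exponential image $\Pi$ of one of its tangent planes is a properly embedded analytic surface containing an open piece of $u_1$. By analyticity, $\Pi$ is flat and totally geodesic, and it contains the image of $u_1$. As $\Pi$ is convex and contains $\Gamma$, it also contains the image of $u_2$, by (H2) and the maximum principle. So both discs are Riemann maps onto the domain bounded by $\Gamma$ in $\Pi\cong\R^2$. They therefore differ by a conformal automorphism of $D$.
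\end{proof}

\subsection{Examples}

The first example elaborates on the one at the end of \cite{St}, which goes back to \cite{AB}.

\begin{example}\label{ex:star}
Let $n\geq2$. Glue half-planes $H_0,\dots,H_n$, each a copy of $[0,\infty)\times\R$, along their boundary line, the \emph{axis}. The resulting space $X$ is CAT(0). For $1\leq i\leq n$, let $i'$ be the cyclic successor of $i$ in $\{1,\dots,n\}$, and consider the rectangles
\[
P_i=[0,i]\times[-i,i]\subset H_0,\qquad Q_i=[0,1]\times[-i',i]\subset H_i .
\]
Their sides off the axis form a Jordan polygon $\Gamma$ with $4n$ right angles. So $\tau(\Gamma)=2\pi n$.

Let $g\geq0$ and $N=n-1+2g$. Choose heights $1>o_1>\dots>o_N>-1$, and write the cycle $i\mapsto i'$ as a product of $N$ transpositions. Take disjoint copies of the rectangles and glue the $P$'s to the $Q$'s along the axis as follows. Above $o_1$, glue $Q_i$ to $P_i$. At each height $o_j$, change the matching by the next transposition, so that below $o_N$ the rectangle $Q_i$ is glued to $P_{i'}$. We obtain an orientable flat surface $M$ with one boundary circle and $N$ cone points of angle $4\pi$. By Gauss--Bonnet, it has genus $g$.

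The natural map $u:M\to X$ spans $\Gamma$. Away from the cone points it is locally an isometry onto a piece of a convex plane $H_0\cup H_i$, so it satisfies \eqref{eq:star} there. Points have zero capacity, so \eqref{eq:star} holds throughout the interior. By Lemma \ref{lem:crit}, $u$ is a minimal surface.

Near each cone point two of the $P_i$ overlap in $X$. So $u$ fails to be locally injective at $N=\frac\tau{2\pi}-\chi(M)$ points. Interior points of $P_1$ have $n=\frac\tau{2\pi}$ preimages. Thus both bounds in Theorem \ref{thm:count} are attained. For $n=2$ and $g=0$, varying $o_1$ gives a continuum of different minimal discs spanning one curve of total curvature $4\pi$.
\end{example}

\begin{example}\label{ex:infinite}
Take $n=2$ and $g=0$ above, and let $u_k:M_k\to X_k$ be a copy scaled by $2^{-k}$, for $k\geq1$. Glue $X_k$ to $X_{k+1}$ along a short segment, preserving the vertical direction. In $X_k$ the segment lies inside the outer vertical side of $P_2$, and in $X_{k+1}$ it lies inside the outer vertical side of $Q_1$. By Reshetnyak's gluing theorem, the completion $X$ of the union is CAT(0). The discs $M_k$, glued along the same segments and completed by one point, form a closed disc. Its conformal parametrization gives a minimal disc $u$ which spans a rectifiable Jordan curve $\Gamma\subset X$. This disc fails to be locally injective at infinitely many interior points.

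Moreover, $u$ minimizes area. Fold each $X_k$ onto $\C$, sending $H_0$ to a right half-plane and $H_1,H_2$ to the opposite one. After translations, these maps define a short map $\pi:X\to\C$ such that $\pi\circ u$ is holomorphic, with the same conformal factor as $u$. Every Sobolev disc $v$ spanning $\Gamma$ satisfies
\[
\area(v)\geq\area(\pi\circ v)\geq\Big|\oint_{\pi\circ\gamma}x\,dy\Big|=\area(u).
\]
Being conformal and area minimizing, $u$ solves the Plateau problem in the sense of \cite{LW,St}. So finite total curvature cannot be replaced by rectifiability if $B$ is to be finite.
\end{example}

\end{document}
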